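\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{{\mathsf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ed}{\operatorname{ed}}

\title{The Clique Structure of Graphs with Small Least Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a graph of order $n$ whose least adjacency eigenvalue is at least
$-\lambda$. We prove that if the average degree of $G$ is much larger than
$\lambda^4$, then $G$ is close to an edge-disjoint union of large cliques, with
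at most about $\lambda$ cliques through each vertex. The exponent $4$ is best
possible. We deduce that, for fixed $\varepsilon$ and large $n$, a graph that
is $\varepsilon$-far from every disjoint union of cliques has an eigenvalue at
most $-c(\varepsilon n)^{1/4}$. This is optimal in both $\varepsilon$ and $n$,
and it yields two conjectures of R\"aty, Sudakov, and Tomon, on the maximum cut
and on the second eigenvalue. We also obtain the exponent $1/4$ in Chowla's
cosine problem.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. A graph $G$ has $n$ vertices, $m$
edges, and adjacency matrix $A$ with eigenvalues
$\lambda_1\ge\cdots\ge\lambda_n$. If $m\ge1$, then $\lambda_n\le-1$. For a
vertex set $Q$, we write $\one_Q$ for its characteristic vector and $e(Q)$ for
the number of edges inside it. The \emph{density} of $Q$ is $2e(Q)/|Q|^2$. The
symbol $\|\cdot\|$ denotes the Euclidean (Frobenius) norm of a vector, matrix,
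or tensor.

Let $\ed(G)$ be the least number of edge additions and deletions that turn $G$
into a vertex-disjoint union of cliques. A graph is \emph{$\varepsilon$-far}
from a family if at least $\varepsilon n^2$ such changes are needed to reach
the family. A \emph{Tur\'an graph} is a complete multipartite graph whose part
sizes differ by at most one; complete and edgeless graphs are included.

The principle that a small value of $|\lambda_n|$ forces a graph to be built
from cliques goes back to Hoffman \cite{Hoffman}, and Kim, Koolen, and Yang
developed it into a structure theory \cite{KKY}. Those results concern a fixed
least eigenvalue, and their thresholds come from Ramsey's theorem. For dense
graphs, R\"aty, Sudakov, and Tomon proposed two sharp quantitative versions
\cite{RST}; see also \cite{Zhang}. They conjectured that, for fixed
$\varepsilon>0$,
\begin{enumerate}[label=\textup{(C\arabic*)}]
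\item a graph that is $\varepsilon$-far from every disjoint union of cliques
has a cut with at least $m/2+\Omega(n^{5/4})$ edges;
\item a regular graph that is $\varepsilon$-far from every Tur\'an graph
satisfies $\lambda_2=\Omega(n^{1/4})$.
\end{enumerate}

Zhang proved (C2) with $n^{1/4-o(1)}$ and (C1) with $n^{1.01}$ \cite{Zhang}.
Jin, Milojevi\'c, Tomon, and Zhang proved $|\lambda_n|\ge n^{1/4-o(1)}$ for all
graphs far from disjoint unions of cliques \cite{JMTZ}. They also showed that a
graph with average degree $d$ and $|\lambda_n|\le d^\gamma$ has a clique of size
$d^{1-O(\gamma)}$. Janzer, Tomon, and Yip raised the bound in (C1) to
$n^{5/4-o(1)}$ \cite{JTY}. These are the strongest results known to us.

Our main theorem locates the threshold for clique structure at every edge
density.

\begin{theorem}[Clique structure]\label{thm:main}
For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ with the
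following property. If $\lambda\ge1$, $\lambda_n\ge-\lambda$, and
$m\ge C(\varepsilon)\lambda^4n$, then there are vertex sets $Q_1,\ldots,Q_r$
such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item each $Q_i$ has size at least $\lambda^3/\varepsilon$ and density at
least $1-\varepsilon$;
\item each vertex lies in at most $(1+\varepsilon)\lambda$ of the sets, and
$|Q_i\cap Q_j|\le(1+\varepsilon)\lambda$ for $i\ne j$;
\item $\bigl\|A-\sum_i\one_{Q_i}\one_{Q_i}^\T\bigr\|^2\le\varepsilon m$.
\end{enumerate}
\end{theorem}

In particular, all but $\varepsilon m$ edges lie in exactly one $Q_i$.

\begin{theorem}[Distance to a union of cliques]\label{thm:edit}
There are absolute constants $C,c>0$ such that every graph with
$\lambda_n\ge-\lambda$, where $\lambda\ge1$, satisfies
\[
   \ed(G)\le C\bigl(\lambda^4n+\lambda^{3/2}n^{3/2}\bigr).
\]
Consequently, if $\varepsilon\ge n^{-1/5}$ and $\ed(G)\ge\varepsilon n^2$, then
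$\lambda_n\le-c(\varepsilon n)^{1/4}$.
\end{theorem}

The factor $\lambda^4$ in Theorem~\ref{thm:main}, the term $\lambda^4n$, and
the bound $(\varepsilon n)^{1/4}$ all have the optimal order. We do not claim
that the factor $\lambda^{3/2}$ is optimal. Theorem~\ref{thm:edit} implies (C1)
and (C2). Theorem~\ref{thm:main} implies that a sum of $N$ cosines with
distinct positive integer frequencies takes a value at most $-cN^{1/4}$. The
first polynomial bounds for this problem are due to Jin, Milojevi\'c, Tomon,
and Zhang \cite{JMTZ} and to Bedert \cite{Bedert}, whose exponent $1/5-o(1)$
is the best we know of. Chowla's conjectured exponent $1/2$ \cite{Chowla} is
not reached here.

The method shares its emphasis on the rigidity of Gram vectors with
Mojallal's description of the graphs with energy
$2(n-\alpha)$ \cite{Mojallal}, the equality case of a theorem of Kumar and
Pragada \cite{KP}. He represents the vertices by two systems of Gram vectors of
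constant length. Equality in the Cauchy--Schwarz inequality forces vectors to
coincide, and the resulting classes exhibit the graph as a blown-up line graph.
Our argument has a similar outline, in approximate form. Our two systems are the
Gram vectors of $A+\lambda I$ and their tensor squares, whose inner products
agree off the diagonal. When $m\gg\lambda^4n$, this agreement makes a series of
Cauchy--Schwarz inequalities nearly tight.

Several ideas are borrowed. Tensor squares underlie the absolute bound
for equiangular lines, and their use for graph eigenvalues appears in
\cite{Balla,RST,Zhang,JMTZ}. The resolvent in Lemma~\ref{lem:scales} is modelled
on Petz's treatment of equality in the monotonicity of relative entropy
\cite{Petz}. Section~4 is a robust form, for our particular tensors, of the
fact that associative symmetric tensors are orthogonally decomposable
\cite{BDHR}; compare Kitaev's work on almost idempotent channels
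\cite{Kitaev}.

Section~2 introduces the Gram vectors. Section~3 splits the spectrum into
narrow windows, and Section~4 finds the classes inside one window. Section~5
converts them into vertex sets and proves Theorem~\ref{thm:main}. Section~6
proves Theorem~\ref{thm:edit}, Section~7 gives the extremal examples, and
Section~8 derives (C1), (C2), and the cosine bound.

\section{Preliminaries and tensor squares}

In Sections~2--5 we assume that $\lambda\ge1$, $\lambda_n\ge-\lambda$, and
\[
   \delta:=\lambda^4n/m\longrightarrow0.
\]
Every term $o(1)$ is bounded, in absolute value or in norm, by a function of
$\delta$ alone that tends to zero. We often use Markov's inequality in the
following form: a nonnegative random variable with mean $o(1)$ is $o(1)$
outside an event of probability $o(1)$. We write $\preceq$ for the positive
semidefinite order and $\circ$ for the entrywise product, and we identify
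$a\otimes b$ with $ab^\T$.

After replacing $\lambda$ by $(1+\delta)\lambda$, we may assume that
$X:=A+\lambda I$ is positive definite. Put
\[
   \kappa:=\lambda^2-\lambda,\qquad K:=X\circ X=X+\kappa I.
\]
Let $x_u$ be the $u$th column of $X^{1/2}$. Then
\[
   x_u\cdot x_v=X_{uv},\qquad
   \langle x_u\otimes x_u,x_v\otimes x_v\rangle=K_{uv},\qquad
   \sum_ux_ux_u^\T=X.
\]
The symmetric tensors $\Psi_j:=\sum_ux_u^{\otimes j}$ satisfy
\begin{equation}\label{eq:norms}
   \|\Psi_j\|^2=2m+\lambda^jn=(1+o(1))2m\qquad(j=2,3,4).
\end{equation}
Note that $\|X\|=\|\Psi_2\|$ and $\|K\|=\|\Psi_4\|$.

Define $V:\R^n\to\R^n\otimes\R^n$ by
\[
   Va:=\sum_u(K^{-1/2}a)_u\,x_u\otimes x_u.
\]
Since $K$ is the Gram matrix of the tensor squares, $V$ is an isometry. Let
$V_1$ and $V_2$ be the isometries that apply $V$ to the first and to the
second factor of a tensor, respectively.

\begin{lemma}[Splitting a factor]\label{lem:split}
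For $i=1,2$, we have $\|V_i\Psi_3-\Psi_4\|\le\kappa\sqrt n=o(\sqrt m)$.
\end{lemma}

\begin{proof}
Let $x_u'$ be the $u$th column of $K^{1/2}$, so that $Vx_u'=x_u\otimes x_u$.
The square of the norm in question equals
\[
   \Bigl\|\sum_u(x_u-x'_u)\otimes x_u\otimes x_u\Bigr\|^2
   =\tr\bigl((K^{1/2}-X^{1/2})^2K\bigr).
\]
An eigenvalue $\nu$ of $X$ contributes
$\bigl(\nu+\kappa-\sqrt{\nu(\nu+\kappa)}\bigr)^2\le\kappa^2$ to this trace.
\end{proof}

\section{Rigidity of the eigenvalue scales}

We first show that $\Psi_3$ essentially couples only eigenvalues of nearly the
same size. Fix an orthonormal eigenbasis of $X$ with eigenvalues $\nu_i$. Let
$\psi_{ijk}$ be the coordinates of $\Psi_3$ in this basis, and put
$\rho_i:=\nu_i(\nu_i+\kappa)$.

\begin{lemma}[Scale rigidity]\label{lem:scales}
The tensor $U$ with coordinates
$U_{ijk}=\psi_{ijk}(\rho_i-\rho_j)/(\rho_i+\rho_j)$ satisfies
$\|U\|=o(\sqrt m)$.
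\end{lemma}

\begin{proof}
Consider the contraction $W:=V_1^*V_2$ on $n\times n$ matrices. We have
$V^*(a\otimes b)=K^{-1/2}(X^{1/2}a\circ X^{1/2}b)$. Evaluating $W$ on matrices
$ab^\T$, and then taking the adjoint, gives
\begin{align*}
   W(B)&=K^{-1/2}\bigl[X\circ(X^{1/2}BK^{-1/2})\bigr]X^{1/2},\\
   W^*(B)&=X^{1/2}\bigl[X\circ(K^{-1/2}BX^{1/2})\bigr]K^{-1/2}.
\end{align*}
Let $\Delta(B):=(XK)^{1/2}B(XK)^{-1/2}$. This self-adjoint operator multiplies
the $(i,j)$ coordinate by $\sqrt{\rho_i/\rho_j}$. Since $X$ and $K$ commute,
the two formulas show that
\[
   \Delta W=W^*\Delta.
\]

Let these operators act on the first two factors of a tensor of order three,
and put $D:=(I+\Delta^2)^{-1}\Psi_3$. Then $\|D\|\le\|\Psi_3\|$ and
\begin{align*}
   \langle\Psi_3,(I-W)D\rangle
   &=\langle D,(I-W)D\rangle+\langle\Delta D,(I-W^*)\Delta D\rangle\\
   &\ge\langle D,(I-W)D\rangle
   =\tfrac12\|V_1D-V_2D\|^2.
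\end{align*}
By Lemma~\ref{lem:split}, the tensor
$(I-W^*)\Psi_3=V_2^*(V_2\Psi_3-V_1\Psi_3)$ has norm $o(\sqrt m)$, so the
left-hand side is $o(m)$. As $U=\Psi_3-2D$, we obtain
$\|V_1U-V_2U\|=o(\sqrt m)$.

Put $Y:=V_1U$, and define the isometry $\pi$ by $(\pi Y)_{ijkl}=Y_{jkil}$.
Because $U$ is antisymmetric in its first two indices, $V_2U=-\pi Y$. Thus
$\|(I+\pi)Y\|=o(\sqrt m)$. Since $\pi^3=I$, we have
$2Y=(I-\pi+\pi^2)(I+\pi)Y$. Hence $\|U\|=\|Y\|=o(\sqrt m)$.
\end{proof}

\begin{definition}[Windows]\label{def:window}
A \emph{window} is a nonzero subspace $H$ spanned by vectors of the eigenbasis.
Let $k$ be its dimension, let $\theta-\kappa$ be the largest eigenvalue of $X$
on $H$, and let $y_u$ be the projection of $x_u$ onto $H$. Set
\[
   T:=\frac1\theta\sum_uy_u^{\otimes3},\qquad
   S:=\frac1\theta\sum_uy_u^{\otimes4},\qquad
   L_a:=T(a,\cdot,\cdot)\quad(a\in H).
\]
Write $L_1,\ldots,L_k$ for the symmetric matrices $L_a$ of the basis vectors of
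$H$, and set $F:=\sum_hL_h\otimes L_h$.
\end{definition}

For $a\in H$, we have
\begin{equation}\label{eq:contraction}
   \Bigl\|\sum_u(a\cdot x_u)\,x_u\otimes x_u\Bigr\|^2
   =a^\T XKa\le\theta^2\|a\|^2.
\end{equation}
Projection onto $H\otimes H$ gives the first of the bounds
\begin{equation}\label{eq:basic}
   \|L_a\|\le\|a\|,\qquad \sum_hL_h^2\preceq I,\qquad
   \|T\|^2\le k,\qquad \|F\|^2\le k.
\end{equation}
The second follows because $\sum_h\|L_ha\|^2=\|L_a\|^2$. The last two hold
because $\|T\|^2$ and $\|F\|^2$ are the trace and the squared norm of the Gram
matrix of the $L_h$, whose eigenvalues lie in $[0,1]$. This description also
gives $\|F\|^2\ge\|T\|^4/k$.

\begin{proposition}[Good windows]\label{prop:windows}
There are mutually orthogonal windows with $\sum_H\theta^2k=(1+o(1))2m$ such
that, in each of them, $\lambda^3=o(\theta)$, every eigenvalue of $X$ is
$(1-o(1))\theta$, and
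\begin{equation}\label{eq:good}
   \|T\|^2=(1-o(1))k,\qquad \|S-F\|^2=o(k).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\gamma\to0$ so slowly that $\|U\|=o(\gamma\sqrt m)$. Cut the real line
into intervals of length $\gamma$ with a uniformly random shift, and group the
basis vectors according to the interval containing $\log\nu_i$. Put
$t=|\log(\rho_i/\rho_j)|\ge|\log(\nu_i/\nu_j)|$. The indices $i,j$ are separated
with probability at most
\[
   \frac{\min\{t,1\}}\gamma\le\frac3\gamma\tanh\frac t2
   =\frac3\gamma\,\frac{|\rho_i-\rho_j|}{\rho_i+\rho_j}.
\]
By symmetry and the Cauchy--Schwarz inequality, the expected sum of the squared
coordinates of $\Psi_3$ whose three indices are not in one group is at most
$6\|\Psi_3\|\|U\|/\gamma=o(m)$. Thus some shift gives windows with
$\sum_H\theta^2\|T\|^2=(1-o(1))2m$.

Discard the windows with $\theta\le\delta^{-1/2}\lambda^3$. The identity in
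\eqref{eq:contraction} gives $\theta^2\|T\|^2\le\theta\tr(X|_H)$. Since
$\tr X=\lambda n$, the loss is at most $\delta^{1/2}m$. In the remaining
windows $\kappa=o(\theta)$, so all eigenvalues are $(1-o(1))\theta$. By
\eqref{eq:norms},
\[
   \sum_H\theta^2k\le(1+o(1))2m,\qquad
   \sum_H\theta^2\|S\|^2\le\|\Psi_4\|^2=(1+o(1))2m.
\]

In each window, the Cauchy--Schwarz inequality gives
\[
   \|T\|^4=\Bigl(\frac1\theta\sum_uy_u\cdot L_{y_u}y_u\Bigr)^2
   \le k\cdot\frac1\theta\sum_u\|L_{y_u}y_u\|^2=k\langle S,F\rangle.
\]
Hence $\langle S,F\rangle\ge2\|T\|^2-k$, and therefore
$\|S-F\|^2\le\|S\|^2+3k-4\|T\|^2$. Summing over the windows, we find
\[
   \sum_H\theta^2\bigl((k-\|T\|^2)+\|S-F\|^2\bigr)=o(m).
\]
All terms are nonnegative. By Markov's inequality, \eqref{eq:good} holds after
we discard further windows whose values $\theta^2k$ sum to $o(m)$.
\end{proof}

\section{Classes inside a window}

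Fix a window $H$ from Proposition~\ref{prop:windows}. All matrices in this
section act on $H$. Our aim is to find about $k$ almost orthonormal vectors $b$
with $T(b,b,b)=1-o(1)$.

\subsection{Almost commuting projections}

We regard a tensor of order four as an operator on matrices by contracting its
last two indices. Let $P$ be obtained from $F$ by exchanging the two middle
indices. Then
\[
   F(M)=\sum_h\langle L_h,M\rangle L_h,\qquad
   P(M)=\sum_hL_hML_h,\qquad P(aa^\T)=L_a^2.
\]
The operator $P$ is self-adjoint. It is a contraction, by \eqref{eq:basic} and
the Cauchy--Schwarz inequality applied to
$\langle M',P(M)\rangle=\sum_h\langle L_hM',ML_h\rangle$. Since $S$ is a
symmetric tensor, $\|P-S\|=\|F-S\|$. Thus \eqref{eq:good} gives
\begin{equation}\label{eq:PF}
   \|P-F\|^2=o(k),\qquad \|P\|^2,\ \|F\|^2,\ \|S\|^2=(1+o(1))k.
\end{equation}

Put $N_u:=L_{y_u}$. From
$(1-o(1))\theta I\preceq\sum_uy_uy_u^\T\preceq\theta I$, we obtain
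\begin{equation}\label{eq:N}
   \sum_uN_u^2\preceq\theta I,\qquad \sum_u\|N_u\|^2=(1-o(1))\theta k.
\end{equation}

\begin{lemma}[Rounding to projections]\label{lem:projections}
There are orthogonal projections $R_u$ such that
\[
   \sum_{u,v}\|R_uR_v-N_uN_v\|^2=o(\theta^2k).
\]
\end{lemma}

\begin{proof}
Using $N_u^2=P(y_uy_u^\T)$ and \eqref{eq:PF}, we have
\begin{align*}
   \sum_u\|N_u^2\|^2&=\theta\langle P^2,S\rangle
      \le\theta\|P\|\|S\|=(1+o(1))\theta k,\\
   \sum_u\langle N_u^2,N_u\rangle&=\theta\sum_h\langle P(L_h),L_h\rangle
      =\theta\langle P,F\rangle=(1+o(1))\theta k.
\end{align*}
With \eqref{eq:N}, this gives $\sum_u\|N_u^2-N_u\|^2=o(\theta k)$.

Let $R_u$ be the spectral projection of $N_u$ for $[1/2,\infty)$. Comparing
eigenvalues gives $\|R_u-N_u\|\le2\|N_u^2-N_u\|$ and $R_u\preceq4N_u^2$. In
particular, $\sum_vR_v^2\preceq4\theta I$. Since
\[
   R_uR_v-N_uN_v=(R_u-N_u)R_v+N_u(R_v-N_v),
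\]
the sum in the statement is at most
$10\theta\sum_u\|R_u-N_u\|^2=o(\theta^2k)$.
\end{proof}

\subsection{Products of rank one}

\begin{lemma}[Rigid vectors]\label{lem:rank-one}
There is a finite family of unit vectors $a\in H$ with weights $\omega_a>0$
such that
\[
   L_a=aa^\T+o(1),\qquad \sum_a\omega_aaa^\T\preceq I,\qquad
   \sum_a\omega_a=(1-o(1))k.
\]
\end{lemma}

\begin{proof}
Put $Z_{uv}:=\|N_uN_v\|^2=\langle N_u^2,N_v^2\rangle$. By \eqref{eq:N} and
\eqref{eq:PF},
\begin{equation}\label{eq:Z}
   \sum_{u,v}Z_{uv}=\Bigl\|\sum_uN_u^2\Bigr\|^2=(1-o(1))\theta^2k,\qquad
   \sum_{u,v}Z_{uv}^2=\theta^2\|PSP\|^2\le(1+o(1))\theta^2k.
\end{equation}

Let $z_{uv}:=T(y_u,y_v,\cdot)\in H$. The bilinear maps sending $(y_u,y_v)$ to
$z_{uv}$, to $L_{z_{uv}}$, and to $N_uN_v$ have coefficient tensors $T$, $F$,
and $P$, respectively. Every bilinear map $\Phi$ satisfies
$\sum_{u,v}\|\Phi(y_u,y_v)\|^2=(1-o(1))\theta^2\|\Phi\|^2$. Hence
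\begin{equation}\label{eq:z}
   \sum_{u,v}\|N_uN_v-L_{z_{uv}}\|^2=o(\theta^2k),\qquad
   \sum_{u,v}\bigl(\|z_{uv}\|^2-\|L_{z_{uv}}\|^2\bigr)=o(\theta^2k).
\end{equation}
The terms of the second sum are nonnegative by \eqref{eq:basic}.

Choose a pair $(u,v)$ with probability proportional to $Z_{uv}$, and write
$Z=Z_{uv}$, $z=z_{uv}$, and $B=R_uR_v$. By Lemma~\ref{lem:projections} and
\eqref{eq:z}, the following holds with probability $1-o(1)$: the matrices $B$,
$N_uN_v$, and $L_z$ are within $o(\sqrt Z)$ of one another, and
$\|z\|^2=(1+o(1))Z$. Since $L_z$ is symmetric, $\|B-B^\T\|=o(\|B\|)$ on this
event. As $B$ is a product of two orthogonal projections, its singular values
$s_i$ satisfy
\[
   \|B-B^\T\|^2=2\sum_is_i^2(1-s_i^2).
\]
Thus its largest singular value is $1-o(1)$, and $Z\ge1-o(1)$. On the other
hand, the mean of $Z$ is at most $1+o(1)$ by \eqref{eq:Z}. So we may also
require $Z=1+o(1)$, at the cost of probability $o(1)$. By \eqref{eq:Z}, there
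are $(1-o(1))\theta^2k$ pairs with all these properties.

For such a pair, let $s=1+o(1)$ be the largest singular value of $N_uN_v$, and
let $a$ be a corresponding unit left singular vector. The matrix $N_uN_v$ has
norm $1+o(1)$ and is within $o(1)$ of the symmetric matrix $L_z$. Therefore
$L_z=\pm aa^\T+o(1)$, and
\[
   |\langle L_a,za^\T\rangle|=|T(z,a,a)|=1+o(1).
\]
Since $\|L_a\|\le1$ and $\|z\|=1+o(1)$, near equality holds in the
Cauchy--Schwarz inequality, and $L_a=\pm za^\T+o(1)$. The symmetry of $L_a$ now
forces $z=\pm a+o(1)$. After changing the sign of $a$ if necessary, we have
$L_a=aa^\T+o(1)$.

Give $a$ the weight $s^2/\theta^2$. The weights sum to $(1-o(1))k$. Finally,
$s^2aa^\T\preceq N_uN_v^2N_u$, and
$\sum_{u,v}N_uN_v^2N_u\preceq\theta^2I$ by \eqref{eq:N}.
\end{proof}

\subsection{The classes}

\begin{proposition}[One vector for each class]\label{prop:classes}
There is a family of $(1-o(1))k$ vectors $b\in H$ such that
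\[
   \sum_bbb^\T\preceq I,\qquad \|b\|=1-o(1),\qquad T(b,b,b)=1-o(1).
\]
\end{proposition}

\begin{proof}
For two vectors $a,a'$ from Lemma~\ref{lem:rank-one}, evaluate $T(a,a,a')$
first through $L_a$ and then through $L_{a'}$. This gives
\[
   a\cdot a'=(a\cdot a')^2+o(1).
\]
Hence either $a\cdot a'=o(1)$ or $a'=a+o(1)$. For small $\delta$, the relation
$a\cdot a'>1/2$ is therefore an equivalence relation. Let $w_1,w_2,\ldots$ be
the total weights of its classes. Since
$\sum_{a'}\omega_{a'}(a\cdot a')^2\le1$, each $w_j$ is at most $1+o(1)$.

For every $a$, the Cauchy--Schwarz inequality gives
\[
   S(a,a,a,a)=\frac1\theta\sum_u(a\cdot y_u)^4
   \ge\frac{T(a,a,a)^2}{\theta^{-1}\sum_u(a\cdot y_u)^2}\ge1-o(1).
\]
Thus $\Omega:=\sum_a\omega_aa^{\otimes4}$ satisfies
$\langle\Omega,S\rangle\ge(1-o(1))k$. By \eqref{eq:PF},
\[
   (1-o(1))k\le\|\Omega\|^2
   =\sum_{a,a'}\omega_a\omega_{a'}(a\cdot a')^4
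   \le\sum_jw_j^2+o(1)\sum_{a,a'}\omega_a\omega_{a'}(a\cdot a')^2.
\]
The last term is $o(k)$, while $\sum_jw_j\le k$. It follows that
$(1-o(1))k$ classes have weight $1+o(1)$.

For each of these classes, put $b:=w_j^{-1/2}\sum_a\omega_aa$, where the sum is
over the class. By the Cauchy--Schwarz inequality,
$bb^\T\preceq\sum_a\omega_aaa^\T$, with the same range of summation. Moreover,
$b=a+o(1)$ for each $a$ in the class. The estimate for $T(b,b,b)$ follows
because $|T(p,q,r)|\le\|p\|\|q\|\|r\|$ by \eqref{eq:basic}.
\end{proof}

\section{Cells and the proof of the main theorem}

Let $\mathcal B$ be the union, over all good windows, of the families in
Proposition~\ref{prop:classes}. Write $\theta_b$ for the value of $\theta$ in
the window of $b$. The windows are orthogonal, so
\begin{equation}\label{eq:frame}
   \sum_{b\in\mathcal B}bb^\T\preceq I,\qquad
   \sum_{b\in\mathcal B}\theta_b^2=(1+o(1))2m.
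\end{equation}
For distinct $b,b'\in\mathcal B$, the first relation gives
$\|b\|^4+(b\cdot b')^2\le\|b\|^2$. Hence $\|b\|\le1$ and $b\cdot b'=o(1)$.

\begin{lemma}[Cells]\label{lem:cells}
For every $b\in\mathcal B$, there is a vertex set $Q_b$ of size
$(1+o(1))\theta_b$ and density $1-o(1)$ such that $b\cdot x_u=1+o(1)$ for all
$u\in Q_b$.
\end{lemma}

\begin{proof}
Put $\theta=\theta_b$ and $f_u:=b\cdot x_u$. Then $\sum f_u^2\le\theta$ and
$\sum f_u^3=(1-o(1))\theta$. The matrix $M:=\theta^{-1}\sum_uf_ux_ux_u^\T$ has
norm at most $1$ by \eqref{eq:contraction}, and
$\langle M,bb^\T\rangle=1-o(1)$. Thus $M=bb^\T+o(1)$.

For $w\in\R^n$, take the inner product of $bb^\T-M$ with
$\sum_uw_ux_ux_u^\T$. This gives
\[
   \Bigl|\sum_uw_uf_u^2-\frac1\theta w^\T Kf\Bigr|
   \le o(1)\sqrt{w^\T Kw}\le o(1)\Bigl(\sum_u|w_u|+\lambda\|w\|\Bigr).
\]
The vector $f=X^{1/2}b$ lies in the window of $b$, so
$\|Kf/\theta-f\|=o(\sqrt\theta)$. Since $\lambda^2\le\theta$, we get
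\begin{equation}\label{eq:test}
   \Bigl|\sum_uw_u(f_u^2-f_u)\Bigr|
   \le o(1)\Bigl(\sum_u|w_u|+\sqrt\theta\,\|w\|\Bigr).
\end{equation}

Let $0<\beta<1$. Take $w_u=f_u^2-f_u$ if $f_u\ge\beta$, and $w_u=0$ otherwise.
Then $\sum|w_u|\le\theta/\beta$. If $\beta\to0$ slowly enough,
\eqref{eq:test} yields
\[
   \sum_{f_u\ge\beta}f_u^2(f_u-1)^2=\|w\|^2=o(\theta).
\]
Consequently,
\[
   \sum_{f_u\ge\beta}f_u^2=\sum_{f_u\ge\beta}f_u^3-w\cdot f
   \ge\sum_uf_u^3-\beta\theta-o(\theta)=(1-o(1))\theta.
\]
By Markov's inequality, there is a set $Q_b$ on which $f_u=1+o(1)$ and for
which $\sum_{u\in Q_b}f_u^2=(1-o(1))\theta$. This gives the size of $Q_b$. The
density follows from
\[
   (1-o(1))|Q_b|^2\le\Bigl\|\sum_{u\in Q_b}x_u\Bigr\|^2
   =2e(Q_b)+\lambda|Q_b|.\qedhere
\]
\end{proof}

\begin{lemma}[Intersections]\label{lem:intersections}
Let $b,b'$ have norm at most $1$, with $b\cdot b'=o(1)$. If $t$ vertices $u$
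satisfy both $b\cdot x_u=1+o(1)$ and $b'\cdot x_u=1+o(1)$, then
$t\le(1+o(1))\lambda$.
\end{lemma}

\begin{proof}
The sum of their Gram vectors has squared norm at most $t^2+\lambda t$, and its
inner product with $b+b'$ is $(2+o(1))t$. As $\|b+b'\|^2\le2+o(1)$, we obtain
$(2-o(1))t^2\le t^2+\lambda t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that the cells $Q_b$ work once $\delta$ is small in terms of
$\varepsilon$. Property (1) follows from Lemma~\ref{lem:cells} and
$\lambda^3=o(\theta_b)$. Property (2) follows from
$\sum_b(b\cdot x_u)^2\le\|x_u\|^2=\lambda$ and
Lemma~\ref{lem:intersections}.

For (3), put $Y:=\sum_b\one_{Q_b}\one_{Q_b}^\T$ and
$Y'_{uv}:=\sum_b(b\cdot x_u)^2(b\cdot x_v)^2$. Entrywise,
$0\le Y\le(1+o(1))Y'$. For $w\in\R^n$ and $M=\sum_uw_ux_ux_u^\T$, relation
\eqref{eq:frame} gives
\[
   w^\T Y'w=\sum_b(b^\T Mb)^2\le\sum_b\|Mb\|^2\le\|M\|^2=w^\T Kw.
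\]
Thus $0\preceq Y'\preceq K$, and so
$\|Y\|^2\le(1+o(1))\|K\|^2=(1+o(1))2m$. Also,
\[
   \langle A,Y\rangle=\sum_b2e(Q_b)=(1+o(1))2m
\]
by Lemma~\ref{lem:cells} and \eqref{eq:frame}. Since $\|A\|^2=2m$, it follows
that $\|A-Y\|^2=o(m)$.
\end{proof}

\section{The distance to a disjoint union of cliques}

Theorem~\ref{thm:main} has an error proportional to $m$. To remove it, we first
separate the very large dense sets from the rest of the graph. The next lemma
is a quantitative form of the quasi-cliques of \cite{Hoffman,KKY}.

\begin{lemma}[Large dense sets]\label{lem:large}
There are absolute constants $\eta,C_0>0$ with the following property. Suppose
that $\lambda\ge1$, $\lambda_n\ge-\lambda$, and some set of $s\ge C_0\lambda^4$
vertices has density at least $1-\eta$. Then there is a set $Q$ with
$|Q|\ge s/2$ such that each vertex of $Q$ is nonadjacent to at most
$5\lambda^2$ other vertices of $Q$, and each vertex outside $Q$ has at most
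$5\lambda^2$ neighbors in $Q$.
\end{lemma}

\begin{proof}
In this proof, $o(1)$ refers to $\eta\to0$ and $C_0\to\infty$. Let $x_u$ be
Gram vectors of $A+\lambda I$, and let $\bar x_D$ denote their mean over a set
$D$. After deleting $o(s)$ vertices and renaming the size, we have a set $D$ of
size $s$ in which every vertex $u$ is nonadjacent to $t_u=o(s)$ others.

For $u\in D$, write $x_u\cdot\bar x_D=1-p_u$, where
$p_u=(t_u+1-\lambda)/s=o(1)$. Let $\bar p$ be the mean of the $p_u$. The
projections of these $x_u$ onto $\bar x_D^\perp$ have Gram matrix
\[
   \Gamma_{uv}=x_u\cdot x_v-\frac{(1-p_u)(1-p_v)}{1-\bar p}.
\]
Its entries lie in $[0,\lambda]$ on the diagonal, equal $-1+o(1)$ on nonedges,
and are $O(|p_u|+|p_v|+|\bar p|)$ on edges. The Schur product theorem gives
$\sum_{u,v}\Gamma_{uv}^3\ge0$. Hence
\[
   (1-o(1))\sum_ut_u\le\lambda^3s+O\Bigl(s\sum_u|p_u|^3\Bigr)
   \le\lambda^3s+o(1)\sum_u(t_u+\lambda).
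\]
Thus $\sum_ut_u\le2\lambda^3s=o(s^2/\lambda)$. After deleting $o(s)$ more
vertices, we may assume that $t_u=o(s/\lambda)$ for all $u\in D$.

For every vertex $v$ of $G$, put $\phi(v):=x_v\cdot\bar x_D$. Call $v$
\emph{central} if $\phi(v)\ge1-1/(100\lambda)$. All vertices of $D$ are
central. A nonempty set $D'$ of central vertices satisfies
\[
   \|\bar x_{D'}-\bar x_D\|^2
   \le\frac\lambda{|D'|}+\frac\lambda{|D|}+\frac1{50\lambda}.
\]
As $\|x_v\|^2=\lambda$, we conclude that
\begin{equation}\label{eq:central}
   |x_v\cdot\bar x_{D'}-\phi(v)|\ge\tfrac12
   \quad\Longrightarrow\quad |D'|\le5\lambda^2.
\end{equation}

Let $Q:=\{v:\phi(v)\ge1/2\}$, so that $D\subseteq Q$. By \eqref{eq:central}, a
vertex of $Q$ is nonadjacent to at most $5\lambda^2$ other central vertices,
and a vertex outside $Q$ has at most $5\lambda^2$ central neighbors. In
particular, $\phi(v)\ge1-5\lambda^2/|D|$ for $v\in Q$. So every vertex of $Q$
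is central, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edit}]
By interlacing, the eigenvalue hypothesis passes to induced subgraphs. Put
$s_0:=C_0\lambda^4+\lambda\sqrt n$. While the current graph has a set of size
at least $s_0$ and density at least $1-\eta$, take $Q$ from
Lemma~\ref{lem:large}, turn it into an isolated clique, and remove it. Each
round costs at most $5\lambda^2n$ changes, and there are at most $2n/s_0$
rounds. The total cost is at most $10\lambda n^{3/2}$.

It remains to bound the number $m'$ of edges left, all of which we delete.
Either $m'=O(\lambda^4n)$, or Theorem~\ref{thm:main} applies with
$\varepsilon=\min\{\eta,1/2\}$. In the latter case, all $Q_i$ have size less
than $s_0$, and (3) gives
\[
   m'\le\sum_i|Q_i|^2=\sum_v\sum_{i:\,v\in Q_i}|Q_i|\le ns_0+\sum_vr_v.
\]
Here $r_v$ is the sum of the sizes of the sets containing $v$, with one largest
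set omitted. The number $r_v^2$ is at most the sum of $|Q_i||Q_j|$ over ordered
pairs $i\ne j$ with $v\in Q_i\cap Q_j$. By (2),
\[
   \sum_vr_v^2\le2\lambda\Bigl(\sum_i|Q_i|\Bigr)^2\le8\lambda^3n^2.
\]
Hence $m'\le ns_0+3\lambda^{3/2}n^{3/2}$, which proves the bound on $\ed(G)$.

If $\ed(G)\ge\varepsilon n^2$, this bound gives
$|\lambda_n|\ge c\min\{(\varepsilon n)^{1/4},\varepsilon^{2/3}n^{1/3}\}$. The
first term is the minimum when $\varepsilon\ge n^{-1/5}$.
\end{proof}

\section{The extremal examples}

The following graphs are a variant of de Caen's equiangular lines
\cite{deCaen}. If $k$ is a power of $4$, there are $k/2$ orthonormal bases of
$\R^k$ such that vectors from different bases have inner product
$\pm k^{-1/2}$ \cite{CS}. Let $G_k$ have these $N=k^2/2$ vectors as vertices.
Two distinct vectors are adjacent if they lie in the same basis or have
positive inner product.

\begin{proposition}[Sharpness]\label{prop:sharp}
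Put $\lambda=1+\sqrt k/2$. The graph $G_k$ has least eigenvalue at least
$-\lambda$ and average degree $\Omega(\lambda^4)$. Every set of density at
least $3/4$ has at most $32\lambda^3$ vertices, and
$\ed(G_k)\ge(1/4-o(1))N^2$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the Gram matrix of the vectors, so that
$0\preceq\Gamma\preceq(k/2)I$. Let $J$ be the all-ones matrix, and let $B$ be
block diagonal with one all-ones block for each basis. Then
\[
   2A=J+\sqrt k\,\Gamma+B-2\lambda I.
\]
It follows that $-\lambda I\preceq A-J/2\preceq k^{3/2}I$. The lower bound
gives the least eigenvalue and $2m\ge N^2/2-\lambda N$. The upper bound shows
that a set $Q$ of density at least $3/4$ has $|Q|\le4k^{3/2}\le32\lambda^3$.

Finally, let $B_0$ be the block all-ones matrix of any vertex partition. Then
$B_0\succeq0$, $\tr B_0=N$, and $\|B_0\|^2=\langle J,B_0\rangle$. Therefore
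\[
   \|A-B_0\|^2=2m-2\langle A-J/2,B_0\rangle\ge2m-2k^{3/2}N.
\]
The number of changes needed to reach the corresponding union of cliques is
$(\|A-B_0\|^2-N)/2$.
\end{proof}

Thus the conclusion of Theorem~\ref{thm:main} fails for $G_k$ when
$\varepsilon<1/32$, although $m=\Omega(\lambda^4n)$. For large $k$, the disjoint
union of $t$ copies of $G_k$ has $n=tN$ vertices and needs at least $nN/5$
changes. Taking $\varepsilon=1/(5t)$ shows that the orders $\lambda^4n$ and
$(\varepsilon n)^{1/4}$ in Theorem~\ref{thm:edit} cannot be improved.

\section{Further consequences}

The first two corollaries are the conjectures (C1) and (C2). The rounding step
in the first proof is due to Janzer, Tomon, and Yip \cite{JTY}.

\begin{corollary}[Maximum cut]\label{cor:cut}
There is an absolute constant $c>0$ such that, if $\varepsilon\ge n^{-1/5}$ and
$\ed(G)\ge\varepsilon n^2$, then $G$ has a cut with at least
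$m/2+c(\varepsilon n)^{5/4}$ edges.
\end{corollary}

\begin{proof}
If $G'$ is obtained by deleting fewer than $\varepsilon n/2$ vertices, then
$\ed(G')\ge\varepsilon n^2/2$. By the first part of Theorem~\ref{thm:edit},
every such $G'$ has an eigenvalue at most $-\mu$, where
$\mu=c'(\varepsilon n)^{1/4}$ and $c'>0$ is absolute.

Put $g(z):=-z^\T Az-\mu\|z\|^2$ for $z\in[-1,1]^n$, and start at $z=0$. Suppose
that fewer than $\varepsilon n/2$ coordinates equal $\pm1$. Take an eigenvector
for the least eigenvalue of the subgraph induced by the other coordinates. The
function $g$ is convex in this direction. Moving to one of the two ends of the
segment inside the cube therefore makes one more coordinate $\pm1$ without
decreasing $g$.

The process ends with $g(z)\ge0$ and $\|z\|^2\ge\varepsilon n/2$. Independent
random signs with means $z_u$ define a cut of expected size
$m/2-z^\T Az/4\ge m/2+\mu\varepsilon n/8$.
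\end{proof}

\begin{corollary}[Second eigenvalue]\label{cor:second}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that every
sufficiently large regular graph that is $\varepsilon$-far from all Tur\'an
graphs satisfies $\lambda_2\ge c(\varepsilon)n^{1/4}$.
\end{corollary}

\begin{proof}
Otherwise there is a sequence of such graphs with $n\to\infty$ and
$\lambda_2=o(n^{1/4})$. The complement of $G$ has least eigenvalue
$-1-\lambda_2$. By Theorem~\ref{thm:edit}, $G$ is within $o(n^2)$ changes of a
complete multipartite graph, say with part sizes $n_i$. If $G$ has degree
$n-s$, comparing degrees gives $\sum_in_i|n_i-s|=o(n^2)$. Since $G$ is
$\varepsilon$-far from the complete graph, $s\ge\varepsilon n$. Thus all but
$o(n)$ vertices lie in parts of size $(1+o(1))s$. Moving $o(n)$ vertices
produces a Tur\'an graph, a contradiction.
\end{proof}

\begin{corollary}[Cosine sums]\label{cor:chowla}
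There is an absolute constant $c>0$ such that every nonempty finite set
$\Lambda$ of positive integers satisfies
\[
   \min_{\xi\in\R}\sum_{j\in\Lambda}\cos(j\xi)\le-c|\Lambda|^{1/4}.
\]
\end{corollary}

\begin{proof}
Denote the minimum by $-\lambda/2$, and choose a prime $p>8\max\Lambda$. The
Cayley graph of $\mathbb Z_p$ with connection set $\Lambda\cup-\Lambda$ has
degree $d=2|\Lambda|$. Its eigenvalues are values of twice the cosine sum, so
they are at least $-\lambda$, and $1\le\lambda\le d$. Suppose that
$\lambda^4/d\to0$ along some sequence of sets. Then Sections~2--5 apply.

Let $Q=Q_b$ be a largest cell. The squares of the cell sizes sum to
$(1+o(1))dp$, and each vertex lies in at most $(1+o(1))\lambda$ cells. Hence
$|Q|\ge(1-o(1))d/\lambda$.

Let $\bar x$ and $M$ be the means of $x_u$ and $x_ux_u^\T$ over $Q$. Both have
squared norm at most $1+\lambda^2/|Q|=1+o(1)$. By Lemma~\ref{lem:cells},
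$\bar x=b+o(1)$ and $M=bb^\T+o(1)$. Translation by $t$ is an orthogonal map
sending $x_u$ to $x_{u+t}$; denote the translates by $b_t$, $\bar x_t$, and
$M_t$. Since $K=X+\kappa I$, we have
$\langle M,M_t\rangle=\bar x\cdot\bar x_t+o(1)$. Therefore
\[
   (b\cdot b_t)^2=b\cdot b_t+o(1).
\]
So either $b\cdot b_t=o(1)$ or $b_t=b+o(1)$, and the elements $t$ of the second
kind form a subgroup of $\mathbb Z_p$. The mean of $\bar x\cdot\bar x_t$ over
all $t$ is $(d+\lambda)/p\le1/2+o(1)$, so this subgroup is trivial.

Lemma~\ref{lem:intersections} now gives $|Q\cap(Q+t)|\le(1+o(1))\lambda$ for
$t\ne0$. Consequently,
\[
   (1-o(1))\frac{d^2}{\lambda^2}\le2e(Q)
   =\sum_{t\in\Lambda\cup-\Lambda}|Q\cap(Q+t)|\le(1+o(1))\lambda d.
\]
Thus $d\le(1+o(1))\lambda^3$, contrary to $\lambda^4/d\to0$.
\end{proof}

\end{document}
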